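\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\begin{document}
\title[Conjugacy of braids in logarithmic space]{A logspace solution to the conjugacy problem in the braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every fixed $n$, we give a deterministic algorithm which decides whether two $n$-strand braids are conjugate and, if so, finds a conjugating braid. Its working memory is logarithmic in the length of the input, which is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Given two words $x,y$ in the generators of a group, the \emph{conjugacy decision problem} (CDP) asks whether $gxg^{-1}=y$ for some $g$, and the \emph{conjugacy search problem} (CSP) asks for such a $g$. For the braid groups $B_n$ both were solved by Garside \cite{Gar}.

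Most later work concerns running time. Calvez and Wiest \cite{CW} solved both problems in $B_4$ in cubic time. For fixed $n$, Calvez \cite{Cal} determined the Nielsen--Thurston type of a braid in quadratic time. For mapping classes, canonical reduction systems \cite{BW} and invariant foliations \cite{MSTY} can be computed in polynomial time. These algorithms store normal forms or coordinates of curves, which takes at least linear memory.

Less is known about computations in logarithmic space. The braid groups are linear \cite{Big,Kra}, so their word problem is solvable in logspace \cite{LZ}. Logspace solutions to the conjugacy problem were given by Diekert and Kausch \cite{DK} for right-angled Artin groups, and by Elder and Kalka \cite{EK} for a class of Garside groups which contains $B_3$ but no $B_n$ with $n\geqslant4$. We treat all braid groups.

\begin{thm}\label{main}
For every $n\geqslant2$, there is a deterministic algorithm solving CDP and CSP in $B_n$ with $O(\log\ell)$ bits of working memory, where $\ell$ is the length of the input words.
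\end{thm}

The bound is optimal: deciding whether $\sigma_1^a$ and $\sigma_1^b$ are conjugate means comparing two integers written in unary, which requires logarithmic space. A logspace algorithm runs in polynomial time, so the theorem extends the polynomial time solution of \cite{CW} to every $n$, with exponentially less memory. We do not control the degree of the polynomial, and we make no claim to lower the exponent $3$ for $B_4$.

Our main tool concerns the \emph{hull} $H_\theta(X)$ of a finite subset $X$ of $B_n/\langle\Delta^2\rangle$, in the sense of \cite{BKMM}. It consists of the elements all of whose subsurface projections lie between those of $X$, up to an error $\theta$. We say that a set can be \emph{listed} if a logspace algorithm prints a list of words in which each of its elements is represented. Superfluous words are allowed.

\begin{thm}\label{hull}
Fix $n\geqslant3$, $\kappa$ and $\theta$. Given words for a set $X$ of at most $\kappa$ elements of $B_n/\langle\Delta^2\rangle$, the hull $H_\theta(X)$ can be listed.
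\end{thm}

The proof is by induction on $n$. We first show that the braids obtained from elements of a hull by deleting a strand can be listed. This lets us describe a move in the stabilizer of a curve by $O(\log\ell)$ bits. We then straighten paths in the curve graph recursively, keeping only a short piece of each geodesic. This piece is selected by means of the Garside length, which is visible in the Lawrence--Krammer representation. The recursion has depth $O(\log\ell/\log\log\ell)$, and the method of Cook and Mertz \cite{CM} evaluates it in logspace.

Following the case division used by Masur and Minsky \cite{MM2} and Tao \cite{Tao} to bound the length of conjugators, we deduce:

\begin{thm}\label{cand}
Fix $n\geqslant3$. Given $x,y\in B_n$, one can print in logspace a list of braids with the following property: if a coset of the pure braid group contains an element conjugating $x$ to $y$, then the list contains such an element of that coset.
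\end{thm}

\noindent\textbf{ALGORITHM.} INPUT: two words $x,y\in B_n$.
\begin{itemize}
\item[(1)] Run through the list of Theorem~\ref{cand}, recomputing its letters when they are needed.
\item[(2)] For each word $g$, test whether $gxg^{-1}=y$. If so, print $g$ and stop.
\item[(3)] If the list is exhausted, report that $x$ and $y$ are not conjugate.
\end{itemize}

Section~\ref{S:pre} collects the tools we need. Theorem~\ref{hull} is proved in Section~\ref{S:hull}, and Theorems~\ref{cand} and~\ref{main} in Section~\ref{S:end}.

\section{Prerequisites}\label{S:pre}

We fix $n\geqslant3$. Let $S$ be the sphere with punctures $1,\dots,n,\infty$. Then $\Gamma=B_n/\langle\Delta^2\rangle$ is the group of mapping classes of $S$ fixing $\infty$. Its pure subgroup is denoted $G=G_n$. The letter $C$ stands for constants, independent of the input, which may change from line to line.

\subsection{Computing in small space}

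Logspace algorithms have outputs of polynomial length and can be composed. By Reingold's theorem \cite{Rei}, one can decide in logspace whether two vertices of an undirected graph are connected, and print a path between them.

Let $L$ be the size of the input. A \emph{table} is a sequence of $(\log L)^{O(1)}$ entries of $O(\log L)$ bits each. It has an address of $O(\log L)$ bits. A \emph{step} produces a table from $(\log L)^{O(1)}$ earlier tables, whose addresses are computable in logspace from its own. Each bit of the new table must be computed by a machine with $O(\log\log L)$ bits of memory, which may ask \emph{questions}. A question is a predicate, computable in space $O(\log L)$, of the input, the address, the memory of the machine, and at most two entries of the earlier tables. The next lemma is a form of the Cook--Mertz procedure \cite{CM}.

\begin{lem}\label{CM}
In a recursion of depth $O(\log L/\log\log L)$ made of finitely many kinds of steps, every entry is computable in space $O(\log L)$.
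\end{lem}

\begin{proof}
Write entries as vectors in $F_0^m$, where $\#F_0=2^{\lceil\log_2\log L\rceil}$ and $m=O(\log L/\log\log L)$. Embed $F_0$ in a field $F$ of characteristic $2$ with $2m\,\#F_0+1<\#F\leqslant(\log L)^{O(1)}$. As a function of its two entries, a question extends to a polynomial $P$ on $F^{2m}$ of degree less than $\#F-1$. Lagrange's formula evaluates $P$ in space $O(\log L)$. For all $\tau,v\in F^{2m}$ we have
$$\sum_{\lambda\in F^*}P(\lambda\tau+v)=P(v).$$
We use a single register $\tau\in F^{2m}$, which every recursive call restores to the state in which it found it. To answer a question about $v$, do the following for each $\lambda\in F^*$. Multiply the register by $\lambda$. Add $v$ to it one coordinate at a time, computing the bits of $v$ recursively. Add the value of $P$ on the register to a running sum. Then undo the first two operations.

Each level of the recursion stores $O(\log\log L)$ bits. The current address can be recomputed from these. No recursive call is made while $P$ is being evaluated, so the space used for this is shared by all levels.
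\end{proof}

\subsection{Reminders on Garside theory}

We use the classical Garside structure, with prefix order $\preccurlyeq$, greatest common prefix $\wedge$, and the usual functions $\inf$ and $\sup$. Put $D(x,y)=\sup(x^{-1}y)-\inf(x^{-1}y)$. This is a pseudometric on $\Gamma$, quasi-isometric to the word metric.

The Lawrence--Krammer representation of $B_n$ over $\Z[q^{\pm1},t^{\pm1}]$ is faithful, and the extreme exponents of $t$ in the matrix of $x$ are $\inf x$ and $\sup x$. This is \cite[Theorems B and C]{Kra}, combined with the fact that $\Delta$ acts as $t$ times an invertible matrix not involving $t$. Evaluating and interpolating modulo small primes, one computes $D$ and solves the word problems of $B_n$ and $\Gamma$ in logspace.

Identify $G$ with the group of pure braids whose first two strands have linking number zero. A \emph{fingerprint} is a homomorphism from $G$ obtained from this representation by giving integer values to $q,t$ and reducing modulo a prime $p\nmid qt$.

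\begin{lem}\label{finger}
Given polynomially many nontrivial elements of $G$ of polynomial length, some fingerprint with $p,q,t$ polynomially bounded kills none of them.
\end{lem}

\begin{proof}
For each element, take a nonzero entry of its matrix minus the identity, and clear denominators. The product of these entries has polynomial degree and coefficients of polynomial bit length. It is nonzero at a polynomially bounded pair of positive integers $(q,t)$, and its value there has only polynomially many prime factors.
\end{proof}

The paths in the next lemma are the preferred paths of \cite{CW2}.

\begin{lem}\label{garside}
For $x,y,b\in\Gamma$ there is a sequence $(p_j)_{-u\leqslant j\leqslant v}$ from $x$ to $y$, up to right multiplication by $\Delta$, such that $u,v\geqslant0$, $u+v=D(x,y)$, $D(p_j,p_{j+1})\leqslant1$, and $D(b,p_j)\geqslant\max(D(b,p_0),|j|)$.
\end{lem}

\begin{proof}
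We may assume that $b=1$ and that $x,y$ are braids of infimum $0$. Then $u=\sup(y^{-1}x)$ and $v=\sup(x^{-1}y)$ are nonnegative, and $v\leqslant\sup y$. For $j\geqslant0$ put $p_j=y\wedge x\Delta^j$ and $p_{-j}=x\wedge y\Delta^j$. We have $p_j\preccurlyeq p_{j+1}\preccurlyeq p_j\Delta$ and $p_v=y$. For $0\leqslant j\leqslant v$, the braid $p_j$ has infimum $0$. It has the prefixes $p_0$ and $y\wedge\Delta^j$, and the latter has supremum $j$. Negative indices are symmetric.
\end{proof}

\subsection{Curves and hulls}

Curves are simple, essential and non-peripheral. Fix a finite set of \emph{standard} multicurves which meets every $G$-orbit, is closed under taking subsets, and contains curves whose Dehn twists generate $G$. These twists are our generators. An element $z$ \emph{carries} a multicurve $v$ if $z^{-1}v$ is standard. Curves are given in the form $zc$ with $c$ standard. Their equality and disjointness are then instances of the word problem, since they mean that two twists are equal or commute.

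Let $d$ be the distance in the curve graph $\cC(S)$, and let $[\alpha,\beta]$ denote a geodesic. We regard $z\in\Gamma$ as the vertex $zc_0$, for a fixed standard curve $c_0$. For a subsurface $Y$, possibly an annulus, $d_Y(z,z')$ is the distance in $\cC(Y)$ between the projections of $z\mu$ and $z'\mu$, for a fixed marking $\mu$. The hull $H_\theta(X)$ is the set of $z\in\Gamma$ such that for every $Y$ there are $x,y\in X$ with
\begin{equation}\label{between}
d_Y(x,z)+d_Y(z,y)\leqslant d_Y(x,y)+\theta .
\end{equation}
We write $H(X)$ when $\theta$ is a large enough constant. We use the following results of Masur and Minsky \cite{MM1,MM2} and their standard consequences.

\begin{itemize}
\item[(M1)] The graphs $\cC(Y)$ are hyperbolic, and the translation lengths of pseudo-Anosov elements have a positive lower bound. The distances $d_Y$ are uniformly coarsely Lipschitz on $\Gamma$, and also along paths in $\cC(S)$ all of whose vertices cut $Y$.
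\item[(M2)] A geodesic all of whose vertices cut a proper subsurface $Y$ has projection to $\cC(Y)$ of diameter at most $C$.
\item[(M3)] For every large threshold, the word distance is comparable to the sum of those $d_Y$ which exceed it. Any two elements of $G$ are joined by a \emph{hierarchy path}: a uniform quasigeodesic of $G$ projecting to uniform unparametrized quasigeodesics in all $\cC(Y)$. If all $d_Y$ between the two elements are at most $B\geqslant1$, its length is at most $CB^n$, since a hierarchy has fewer than $n$ levels.
\item[(M4)] A multicurve satisfying \eqref{between} for all $Y$ which it cuts is carried by a pure element of $H(X)$. (Complete it to a marking using the projections of a point of $X$.) By (M2) and Behrstock's inequality \cite{Beh}, this applies, with $X=\{x,y\}$, to any multicurve made of boundary curves of subsurfaces $Z$ with $d_Z(x,y)$ large.
\item[(M5)] Let $n\geqslant4$. A sequence of multicurves $v_0,\dots,v_m$ is a \emph{tight geodesic} if every choice of components is a geodesic, and each $v_i$ with $0<i<m$ is contained in the boundary of the subsurface filled by $v_{i-1}\cup v_{i+1}$. Any two curves are joined by one. If $v_i$ cuts $Y$, then so do all earlier terms or all later terms. So by (M2) and (M4), if $g,g'$ carry $v_0,v_m$, then each $v_i\cup v_{i+1}$ is carried by a pure element of $H(g,g')$.
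\end{itemize}

\begin{lem}\label{transfer}
For every $\theta$ there are $R,\theta'$ as follows. If $y\in H_\theta(z,z')$, and $[z,g]$ and $[z',g']$ stay at distance at least $R$ from $y$, then $y\in H_{\theta'}(g,g')$.
\end{lem}

\begin{proof}
Quadrilaterals are thin, so $y$ is close to $[g,g']$. Let $Y$ be proper. If $\partial Y$ is within $R-3$ of $y$, then $d_Y(z,g)$ and $d_Y(z',g')$ are bounded by (M2). Otherwise $\partial Y$ cannot be close to both $[y,g]$ and $[y,g']$, so $d_Y(y,g)$ or $d_Y(y,g')$ is bounded.
\end{proof}

Let $f_j\colon G_n\to G_{n-1}$ fill in the puncture $j\neq\infty$. For a nonempty multicurve $\sigma$ and a component $Z$ of $S\setminus\sigma$, let $G_Z$ be the pure mapping class group of the punctured sphere $Z$. The puncture of $Z$ facing $\infty$ plays the role of $\infty$.

\begin{lem}\label{split}
There is a homomorphism $G\to\Z^\sigma\times\prod_ZG_Z$ whose restriction to $\Stab_G(\sigma)$ is an isomorphism. On this subgroup, the $G_Z$-coordinate is the restriction to $Z$, and the twists about $\sigma$ map to the basis of $\Z^\sigma$. If $n\geqslant4$, every coordinate factors through some $f_j$.
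\end{lem}

\begin{proof}
To map onto $G_Z$, fill in all but one of the punctures behind each boundary curve of $Z$, keeping $\infty$. For $\gamma\in\sigma$, choose four punctures, including $\infty$, such that $\gamma$ is the only curve of $\sigma$ separating them two from two, and fill in the others. The twist about $\gamma$ becomes a member of a basis of the free group $G_3$, and we compose with a homomorphism to $\Z$ taking it to $1$. The lemma follows, because restriction maps $\Stab_G(\sigma)$ onto $\prod G_Z$ with kernel the group of twists about $\sigma$.
\end{proof}

In particular, for $n\geqslant4$ and $c$ standard, fixed substitutions turn words for $f_1(u),\dots,f_n(u)$ into a word for $u$, whenever $u\in\Stab_G(c)$. Applied to arbitrary words, they still produce an element of $\Stab_G(c)$.

\section{Proof of Theorem \ref{hull}}\label{S:hull}

\subsection{A norm on the pure mapping class group}

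Let $w$ be a word of length $\ell\geqslant1$ in the generators of $G$, with prefixes $x_0=1,x_1,\dots,x_\ell$. Give $S$ a complete hyperbolic metric of finite area. Arcs are taken to be geodesic. Let $T$ consist of $n$ disjoint arcs from $\infty$ to itself, each enclosing one of the other punctures, and extend it to an ideal triangulation $T^+$. Put $\size(h)=i(hT^+,T^+)$.

Let $\mathcal A$ be the connected graph whose vertices are the lifts of $\infty$ to $\partial\mathbb H^2$ and whose edges are all lifts of arcs of $x_0T,\dots,x_\ell T$. The \emph{norm} $\|z\|$ of $z\in G$ is the largest distance in $\mathcal A$ between the endpoints of a lift of an arc of $zT$. We shall prove the following by induction on $n$.

\begin{prop}\label{ball}
Given $w$ and an integer $N$ in unary, the set of $z\in G$ with $\|z\|\leqslant N$ can be listed.
\end{prop}

We put $L=\ell+N$. By increasing $N$, we may assume that $L$ exceeds any given constant.

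\begin{lem}\label{norm}
Let $z,h\in G$.
\begin{itemize}
\item[(i)] If $n\geqslant4$, the norm of $f_j(z)$ with respect to $f_j(w)$ is at most $\|z\|$.
\item[(ii)] $\|zh\|\leqslant C(1+\size(h))\|z\|$.
\item[(iii)] If $z\in H_\theta(X)$, where $X\subset G$ has at most $\kappa$ elements, all of norm at most $B$, then $\|z\|\leqslant C(B+\ell)$, with $C=C(n,\kappa,\theta)$.
\end{itemize}
\end{lem}

\begin{proof}
Filling in a puncture induces a map between the graphs $\mathcal A$ which sends edges to edges or vertices. This gives (i).

The complementary regions of $T$ are a polygon and once-punctured monogons, and a simple geodesic cannot wind more than once around a puncture. So when a lift of a simple arc passes through a lifted region, its entry and exit are joined by boundedly many sides of that region. Applying this to $zT$ and the arcs of $zhT$ gives (ii).

For (iii), suppose first that a lift $\alpha$ of an arc of $x_sT$ crosses a lift $e$ of an arc of $x_tT$, with $t<s$. The endpoints of $e$ are joined by at most $C$ lifts of arcs of $x_{t+1}T$, and $\alpha$ crosses one of these or shares an endpoint with one. By induction, $\alpha$ and $e$ are within $C\ell$ of each other in $\mathcal A$. Two paths in $\mathcal A$ with linked endpoints share a vertex or contain crossing edges. So if two lifts of arcs of $XT=\bigcup_{x\in X}xT$ cross, their four endpoints are within $2B+C\ell$ of each other.

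Call two lifts of arcs of $XT$ \emph{neighbours} if they cross or share an endpoint. It now suffices to join the endpoints of any lift $e$ of an arc of $zT$ by a bounded chain of neighbours. This statement does not involve $w$, so we may assume $z=1$. Fix $x\in X$.

\emph{Claim.} There is $\varepsilon=\varepsilon(n,\kappa,\theta)>0$ such that any two lifts of arcs of $xT$ which cross $e$ with $\varepsilon$-close unit tangent vectors are neighbours or have a common neighbour.

The claim suffices. Indeed, simple geodesics do not cross near the cusps, so the lifts crossing $e$ fall into boundedly many classes of $\varepsilon$-close ones. By the proof of (ii), successive lifts along $e$ are joined by bounded chains, and so are the first and last lifts to the ends of $e$. We jump from each lift we reach to the last member of its class.

Suppose that the claim fails for sets $X_i$, elements $g_i\in X_i$ and lifts $\alpha_i,\alpha_i'$ of arcs of $g_iT$, with $\varepsilon_i\to0$. We pass to subsequences freely. Both $\alpha_i$ and $\alpha_i'$ converge to a lift $\alpha$ of a simple geodesic. If $\alpha$ ends at a cusp, then $\alpha_i$ and $\alpha_i'$ end there for large $i$, a contradiction. So the closure of the image of $\alpha$ contains a compact minimal lamination $\lambda$. Let $Y$ be the subsurface it fills, an annulus if $\lambda$ is closed. By \eqref{between} and hyperbolicity, there are $h_i\in X_i$ such that the Gromov product of $g_i$ and $h_i$ in $\cC(Y)$, based at $1$, is bounded.

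The system $h_iT$ fills, so it crosses $\lambda$. If the crossing angles can be chosen bounded away from $0$, a limiting leaf crosses the image of $\alpha$ transversely. Then a lift of an arc of $h_iT$ crosses both $\alpha_i$ and $\alpha_i'$, a contradiction. So the Hausdorff limits of $g_iT$ and $h_iT$ both contain $\lambda$. If $\lambda$ is not closed, the projections of $g_i$ and $h_i$ therefore converge to the same point of $\partial\cC(Y)$, by Klarreich's theorem in the form given in \cite{Ham}. This contradicts the bound on their Gromov product.

If $\lambda$ is closed, both systems twist more and more around it, and the bound forces the directions to be opposite. The geodesics $\alpha_i,\alpha_i'$ follow a lift $\tilde\lambda$ along a long common segment. Their initial endpoints are on one side of $\tilde\lambda$ and their final endpoints on the other. A lift of an arc of $h_iT$ crossing $\tilde\lambda$ near the middle of this segment has the two sides interchanged, so it crosses both. This last contradiction proves the claim.
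\end{proof}

Proposition~\ref{ball} implies Theorem~\ref{hull} for the same $n$. Indeed, after moving $X$ and the points of its hull a bounded distance, we may assume that they are pure. Choose $w$ with the elements of $X$ among its prefixes, and apply Lemma~\ref{norm}(iii) with $B=1$.

The \emph{itinerary} of an arc is the sequence of its oriented crossings with $T^+$. A simple arc which repeats a closed itinerary many times twists around a curve, and conversely. Thus the largest exponent of a power occurring in the itineraries of $zT$ differs by a bounded amount from the maximum of $d_Y(1,z)$ over annuli $Y$. For $z=x_s$ it is at most $C\ell$, by (M1).

\begin{lem}\label{near}
Let $\|z\|\leqslant N$.
\begin{itemize}
\item[(i)] Each itinerary of $zT$ is covered by $CN$ letters and $N$ subwords which also occur in itineraries of the $x_sT$.
\item[(ii)] We have $z=z'h^{-1}$, where $\size(h)\leqslant L^3$, $\|z'\|\leqslant L^5$, and $z'$ is within $C$ of $[x_0,x_s]$ in $\cC(S)$ for some $s$.
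\end{itemize}
\end{lem}

\begin{proof}
(i) Join the endpoints of a lift $\tilde\gamma$ of the arc by at most $N$ edges of $\mathcal A$. A lifted edge of $T^+$ crossed by $\tilde\gamma$ is crossed by an edge of this path or ends at one of its vertices. As $\gamma$ is simple, each vertex accounts for boundedly many crossings. The crossings shared with a given edge are consecutive in both itineraries.

(ii) Let $\gamma$ be the arc of $zT$ with the longest itinerary, of length $m$. If $m\leqslant CN\ell$, take $z'=1$. Otherwise, by (i), $\gamma$ shares a subword $\xi$ of length at least $m/2N$ with an arc $\alpha$ of some $x_sT$. The least period $p$ of $\xi$ is at least $m/(CN\ell)$. Among the first $p$ letters of $\xi$, some oriented crossing, with an edge $e$ say, occurs $r\geqslant\max(2,p/C)$ times.

The distance between two of these occurrences is not a period of $\xi$. So the two strands diverge, forwards or backwards, within $\xi$. Hence the $r$ crossing points are ordered along $e$ in the same way for $\gamma$ as for $\alpha$. By averaging, there are two of them, adjacent in this order, with the following properties. The segment of $e$ between their positions on $\gamma$ meets $zT$ at most $Cm/r$ times. The segment between their positions on $\alpha$ meets $x_sT$ at most $C\,i(x_sT,T^+)/r$ times.

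Closing up the part of $\gamma$ or of $\alpha$ between these two crossings gives the same free homotopy class. It is nontrivial because its itinerary is cyclically reduced, and non-peripheral because $\gamma$ is simple. Surgery on its geodesic representative gives a curve $c$ whose intersection numbers are at most twice as large. So
$$i(c,zT)\leqslant CN\ell,\qquad i(c,T^+)\leqslant Cr,\qquad i(c,x_sT)\leqslant C\,i(x_sT,T^+)/r .$$
In a fixed finite filling set of curves, choose $\beta,\beta'$ maximizing $i(\beta,x_s\beta')$. Then $i(c,\beta)\,i(c,x_s\beta')\leqslant C\,i(\beta,x_s\beta')$. By Bowditch \cite{Bow}, a curve satisfying this inequality is at bounded distance from $[\beta,x_s\beta']$. (For the Farey graph this is classical.)

Finally, complete $z^{-1}c$ to a filling graph using boundedly many subarcs of $T^+$. There are finitely many such graphs modulo $G$, so $z^{-1}c$ is carried by some $h\in G$ of size at most $CN\ell$. Put $z'=zh$ and apply Lemma~\ref{norm}(ii).
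\end{proof}

The elements of size at most $L^3$ can be listed. Indeed, the normal coordinates of $hT^+$ take $O(\log L)$ bits, and the intersection number of two distinct triangulations can always be lowered by a flip \cite{DP}. We run through all coordinate vectors, and print a word for $h$ while performing such flips.

\begin{proof}[Proof of Proposition~\ref{ball} for $n=3$]
Each edge of the Farey graph separates it, so the element $z'$ of Lemma~\ref{near} is at bounded distance in $\cC(S)$ from some $x_t$. Thus $x_t^{-1}z'$ is a product of boundedly many powers of standard twists, with exponents controlled by the annular distances $d_Y(x_t,z')$. These are polynomial in $L$, by Lemma~\ref{near}(i) applied to $z'$. We list all the resulting products $z'h^{-1}$.
\end{proof}

From now on $n\geqslant4$, and we assume Proposition~\ref{ball} for fewer strands.

\subsection{Comparing positions along a geodesic}

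Fix $0\leqslant a\leqslant b\leqslant\ell$. For a vertex $v$ of $\cC(S)$, let $\pr(v)$ be the distance from $x_a$ to a point of $[x_a,x_b]$ nearest to $v$. The function
$$\varphi(s)=D(x_a,x_s)-D(x_s,x_b)$$
is computable in logspace and satisfies $\varphi(a)\leqslant\varphi(s)\leqslant\varphi(b)$. The proof of the next lemma uses a contraction estimate in the style of \cite{Beh}. A similar argument for injective spaces appears in \cite{SZ}.

\begin{lem}\label{clock}
If $\pr(x_{s'})\geqslant\pr(x_s)+C\log^2L$, then $\varphi(s')>\varphi(s)$.
\end{lem}

\begin{proof}
Suppose that $[g,p]$ and $[g',p']$ are farther apart than a suitable constant. Then $d_Y(g,p)\leqslant d_Y(g,g')+d_Y(p,p')+C$ for every $Y$, by (M2) if $Y$ is proper and by hyperbolicity if $Y=S$. So (M3) gives
\begin{equation}\label{sep}
D(g,p)\leqslant C\big(D(g,g')+D(p,p')+1\big).
\end{equation}

Next let $\pr(x)\leqslant\pr(g)$, $\pr(g)+A\log L\leqslant\pr(g')\leqslant\pr(y)$ and $D(x,y)\leqslant CL$, where $A$ is a large constant. We claim that
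\begin{equation}\label{barrier}
D(x,y)\geqslant D(x,g)+D(g,y)-C\,D(g,g').
\end{equation}
Take the sequence $(p_j)$ of Lemma~\ref{garside} for $x,y,g$. If $D(g,p_0)\leqslant C\,D(g,g')$ we are done, so suppose that this fails for a large $C$. Truncate the function $\pr$ so that its values lie in $[\pr(g),\pr(g')]$. If its values at $p_i$ and $p_j$ differ by more than a constant, then \eqref{sep} applies, in one order or the other. It bounds both $D(g,p_i)$ and $D(g,p_j)$ by $C(D(g,g')+|i-j|)$. By Lemma~\ref{garside} and our supposition, $\max(|i|,|j|)\leqslant C|i-j|$. So the truncated function changes by a bounded amount each time $|j|$ doubles, and by $O(\log L)$ in all. For $A$ large this is a contradiction, which proves \eqref{barrier}.

On a hierarchy path from $x_a$ to $x_b$, choose successive points $g_i$, $|i|\leqslant A'\log L$, whose projections lie between $\pr(x_s)$ and $\pr(x_{s'})$ and increase by at least $A\log L$ at each index. Let $\tau_i$ be the parameter of $g_i$ on the path, with $\tau_0=0$. We have $|\tau_i|\leqslant CL$. So for any $\varepsilon>0$, if $A'$ is large, there are $i<-1$ and $j>0$ with $\tau_{i+1}-\tau_i\leqslant\varepsilon|\tau_i|$ and $\tau_{j+1}-\tau_j\leqslant\varepsilon\tau_j$. Then $D(g_i,g_{i+1})+D(g_j,g_{j+1})\leqslant C\varepsilon D(g_i,g_j)$. For $\varepsilon$ small, two applications of \eqref{barrier} give
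$$D(x,y)>D(x,g_i)+D(g_j,y)\qquad\text{for }x\in\{x_a,x_s\},\ y\in\{x_{s'},x_b\}.$$
Adding the inequalities for $(x_a,x_{s'})$ and $(x_s,x_b)$, we obtain $D(x_a,x_{s'})+D(x_s,x_b)>D(x_a,x_s)+D(x_{s'},x_b)$, as required.
\end{proof}

\subsection{Names and records}

For each $j$, the induction hypothesis gives a list $\Omega_j$ containing the elements of $G_{n-1}$ of norm at most $L^6$ with respect to $f_j(w)$. A \emph{name} of $z\in G$ is a tuple of positions in $\Omega_1,\dots,\Omega_n$ at which $f_1(z),\dots,f_n(z)$ are represented. It takes $O(\log L)$ bits. A name does not determine $z$. By Lemma~\ref{norm}(i), every element of norm at most $L^6$ has a name. Call a curve \emph{small} if it is carried by an element of norm at most $L^5$.

A \emph{move} goes from a named element $z$ to a named element $z'$ such that $z^{-1}z'$ fixes a standard curve. By Lemma~\ref{split}, the two names and the curve determine a word for $z^{-1}z'$. Given a name of $z$ and a constant $r$, run through all sequences of at most $r$ further names and standard curves. Multiply the resulting words, and keep the product $u$ if the last name is a name of $zu$. This gives in logspace a list $\cL_r(z)$. It contains $z^{-1}z'$ whenever $z'$ is reached from $z$ in at most $r$ moves, and all its members satisfy $d(z,zu)\leqslant Cr$.

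\begin{lem}\label{moves}
For every $R$ there is $r$ with the following property. Let $z,z'$ be named elements carrying small curves $\alpha,\alpha'$ with $d(\alpha,\alpha')\leqslant R$. Then $z'\in z\cL_r(z)$. Moreover, for any tight geodesic $(v_i)$ from $\alpha$ to $\alpha'$, each $v_i\cup v_{i+1}$ is carried by an element of $z\cL_r(z)$.
\end{lem}

\begin{proof}
Let $g,g'$ have norm at most $L^5$ and carry $\alpha,\alpha'$. By (M5) and Lemma~\ref{norm}(iii), $v_i\cup v_{i+1}$ is carried by some $g_i$ of norm at most $CL^5$. Two successive terms of $z,g,g_0,g_1,\dots,g',z'$ carry a common curve. So their quotient lies in a set $\Stab_G(c)f=f\Stab_G(c')$, with $c,c'$ standard and $f$ of bounded length. Spell out $f$ next to a term of norm at most $CL^5$. The intermediate elements have names by Lemma~\ref{norm}(ii), so each letter is a move.
\end{proof}

\begin{lem}\label{tight}
Let $u,v,u'$ be multicurves such that every choice of components is a geodesic. Given words for elements carrying $u\cup v$ and $v\cup u'$, one can decide in logspace whether the sequence $u,v,u'$ is tight.
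\end{lem}

\begin{proof}
The subsurface $F$ filled by $u\cup u'$ is connected. Let $\gamma\in v$, and let $Z$ be the component of $S\setminus\gamma$ containing $F$. Then $\gamma\not\subset\partial F$ if and only if some curve of $Z$, disjoint from $u\cup u'$, separates $u$ from $\gamma$. If there is such a curve, there is one in $\partial F$. By (M5) in $Z$, it is carried by an element of the hull of the images in $G_Z$ of the two given elements. This hull can be listed, as $Z$ has fewer punctures than $S$. We test each candidate curve, reading off separation from the partitions of the punctures.
\end{proof}

A \emph{record} consists of an element $z\in G$, a name of $z$, a standard curve $c$, and an index $s\leqslant\ell$ called its \emph{witness}. We identify it with the vertex $zc$, and define its value under $\varphi$ to be $\varphi(s)$. For the moment we pretend that $z$ fits into an entry of a table. We shall use it only to form products $zu$ and to test equalities $zu=z'u'$, where $u,u'$ are words computable in logspace. At the end, $z$ will be replaced by a fingerprint.

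The \emph{initial} records are $x_s$, with $c=c_0$ and witness $s$. Every other record will be derived from two earlier ones, with elements $z,z'$ and curves $\alpha,\alpha'$, subject to two rules.
\begin{itemize}
\item[(R1)] Its element is $zu$, where $u$ is a member of $\cL_r(z)$, for a constant $r$, followed by at most $\sqrt{\log L}$ letters. It inherits the witness of $z$. It also stores the address of the record of $z$ and the $O(\log L)$ bits describing $u$.
\item[(R2)] If $g,g'$ are any elements carrying $\alpha,\alpha'$, its curve is carried by a pure element of $H(g,g')$.
\end{itemize}
There will be $O(\log L/\log\log L)$ generations of records. By (R2) and Lemma~\ref{norm}(iii), the curve of every record is therefore carried by an element of norm at most $L^2$. By (R1), it is within $\log^2L$ of $x_s$, where $s$ is its witness.

For a constant $R$, we can decide in logspace whether two records are at distance at most $R$. We look for $u\in\cL_r(z)$ with $zu=z'$, and then for a path of length at most $R$ among the curves carried by $z\cL_r(z)$. After translation by $z^{-1}$, this second search involves explicit words only. In the same way, by Lemmas~\ref{moves} and~\ref{tight}, we find a tight geodesic between the two records. Choosing a component of each term, we \emph{interpolate} a geodesic of new records. They satisfy (R1), and (R2) by (M5).

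\subsection{Straightening a path}

Put
$$k=\lfloor(\log L)^{1/(30n)}\rfloor,\qquad E=\lceil\log^3L\rceil .$$
We shall use a constant $K_0$, and a constant $K$ much larger than $K_0$. A constant is \emph{absolute} if it depends on $n$ but not on $K_0$ or $K$.

Let $V$ be a table of records lying within $K_0$ of a union of at most $5k$ geodesics. Make $V$ into a graph by joining records at distance at most $K$. A path in $V$ is \emph{induced} if non-consecutive vertices are more than $K$ apart. In one step we can compute an induced path for every pair of vertices in the same component. To do so, take the path given by Reingold's algorithm and always jump to its last vertex within $K$ of the current one.

\begin{lem}\label{tube}
\begin{itemize}
\item[(i)] Consider two paths in $V$, and a geodesic $\Sigma$ of length at least $Ck^2$. Suppose that, for each path, $\Sigma$ lies within $k$ of a geodesic joining its ends. Then the two paths contain vertices within $K$ of each other and of $\Sigma$.
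\item[(ii)] An induced path from $u$ to $v$ stays within $Ck^2$ of $[u,v]$, and has at most $Ck(d(u,v)+k^2)$ vertices.
\end{itemize}
\end{lem}

\begin{proof}
(i) We may assume that the paths are simple. In a hyperbolic graph, a geodesic lies within $O(\log m)$ of any path of length $m$ with the same ends. As $\log\#V\leqslant k$, the geodesic $\Sigma$ lies within $\rho=Ck$ of both paths.

For each of the $5k$ geodesics, the points of $\Sigma$ within $20\rho$ of it span an interval. Except within $50\rho$ of the ends of this interval, the two geodesics stay within an absolute distance of each other. Choose a segment $\Sigma'\subset\Sigma$ of length $100\rho$, at distance at least $100\rho$ from the ends of $\Sigma$ and of all these intervals. Then every vertex of $V$ within $10\rho$ of $\Sigma'$ is within $K_0+C_0$ of $\Sigma$, with $C_0$ absolute.

The first path comes within $\rho$ of the midpoint of $\Sigma'$, and also leaves the ball of radius $10\rho$ around it. So the projections of its vertices in this ball are $(K/2+K_0+C_0)$-dense in a segment of $\Sigma'$ of length $6\rho$. The second path has a vertex within $\rho$ of the middle of this segment. That vertex is within $K/2+3(K_0+C_0)\leqslant K$ of a vertex of the first path.

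(ii) If a vertex $\gamma$ were farther from $[u,v]$, then $[\gamma,u]$ and $[\gamma,v]$ would run together along a long segment, which we may take more than $K$ from $\gamma$. Applying (i) to the two halves of the path contradicts its being induced. Finally, the vertices of even index are more than $K$ apart, so each of the $5k$ geodesics accounts for at most $C(d(u,v)+k^2)$ of them.
\end{proof}

\begin{prop}\label{straight}
From an induced path $\gamma_0,\dots,\gamma_m$ in $V$, one can compute in boundedly many steps a table of records whose Hausdorff distance from $[\gamma_0,\gamma_m]$ is bounded by an absolute constant.
\end{prop}

\begin{proof}
Suppose first that $m\leqslant k^6$. We construct a quasigeodesic of records from $\gamma_0$ to $\gamma_m$. All constants in this construction are absolute.

\emph{Shortcuts.} Interpolating, we obtain an edge path $e_0,\dots,e_M$ in $\cC(S)$ with $M\leqslant Kk^6$. Let $z_i$ be the element in the record $e_i$, and let $g_i$ be an element of norm at most $L^2$ carrying $e_i$. Let $R$ be a large absolute constant, and let $r$ be given by Lemma~\ref{moves} for $R$. A \emph{shortcut} for $(i,j)$ is an equality
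$$z_iu\,\omega=z_ju',\qquad u\in\cL_r(z_i),\quad u'\in\cL_r(z_j),$$
where $\omega$ is a word of length at most $\Lambda=k^{7n}$. We can search through all candidates in logspace.

For each pair having a shortcut, take the first one. Find a tight geodesic from $c_0$ to $\omega c_0$ by exhaustive search among the shortest sequences of multicurves, using Lemma~\ref{tight}. By (M5) and (M3), words of length $C\Lambda$ suffice to carry it, so a candidate takes $O(\Lambda^2)\leqslant\log L$ bits. Translate this geodesic by $z_iu$. Its ends are then within $Cr$ of $g_i$ and $g_j$. Discard a large constant number of terms at each end. By Lemma~\ref{transfer}, each remaining term is carried by an element $z_iu\omega'\in H(g_i,g_j)$ with $\omega'$ of length at most $C\Lambda$, and this element has a name. So a search through words $\omega'$ and names yields a record for a component of each remaining term. Rules (R1) and (R2) hold.

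Let $U$ consist of these records and the $e_i$. Each point of $U$ is within $C$ of some $[e_i,e_j]$. If $(i,j)$ has a shortcut, then $[e_i,e_j]$ is within $C$ of $U$.

\emph{The set $U$ is quasiconvex.} It suffices to show that every point $y$ of every geodesic $[e_{i_0},e_{j_0}]$ is within $C$ of $U$. A hierarchy path from $g_{i_0}$ to $g_{j_0}$ has a point within $C$ of $y$. We may assume that this point is more than $R$ from all the $e_i$. Follow the hierarchy path in both directions until it first comes within $R$ of them, at elements $z$ near $e_i$ and $z'$ near $e_j$.

Suppose that $Y$ is proper and $d_Y(z,z')$ is large. By (M2), $\partial Y$ is close to the part of the hierarchy path between $z$ and $z'$. Since $R$ is large, all of $e_0,\dots,e_M$ then cut $Y$. So $d_Y(g_{i_0},g_{j_0})\leqslant CM$ by (M1), and hence $d_Y(z,z')\leqslant CM$. This bound also holds for $Y=S$. By (M3), $z^{-1}z'$ has length at most $CM^n\leqslant\Lambda$. By Lemma~\ref{norm}(iii), $z$ and $z'$ have norm at most $L^5$. So Lemma~\ref{moves} provides a shortcut for $(i,j)$. Since $y$ is within $C$ of $[e_i,e_j]$, it is within $C$ of $U$.

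\emph{A shortest path.} Join two points of $U$ if their distance is at most a large constant. By quasiconvexity, the resulting graph is connected and its shortest paths are quasigeodesics of $\cC(S)$, with absolute constants. As $\#U\leqslant k^{7n+13}$, the adjacency matrix has fewer than $\log L$ bits. In one step we write the whole matrix into a single entry. A shortest path from $\gamma_0$ to $\gamma_m$ is computable from this entry in space $O(\log L)$, so one more step extracts it.

Now let $m$ be arbitrary. Apply the construction to all subpaths with at most $k^6$ edges. From each resulting quasigeodesic, delete $k^3$ vertices at each end other than $\gamma_0$ and $\gamma_m$, and collect what remains. By Lemma~\ref{tube}(ii), the ends were within $O(k^2)$ of $[\gamma_0,\gamma_m]$. So the remaining vertices are within an absolute distance of it.

Conversely, let $y\in[\gamma_0,\gamma_m]$. Choose $\gamma_i$ within $O(k)$ of the point at distance $k^4$ before $y$, or $i=0$ if there is no such point. Choose $\gamma_j$ similarly after $y$. By Lemma~\ref{tube}(ii), $|i-j|\leqslant k^6$. The quasigeodesic for this subpath passes within an absolute distance of $y$, at a vertex which was not deleted.
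\end{proof}

We now fix $K_0$, large compared with the constant of Proposition~\ref{straight}, the hyperbolicity constant and the distances $d(x_s,x_{s+1})$. Then we fix $K$.

\subsection{The recursion}

Fix an index $t$ and put $o=x_t$. Write $B(\rho)$ for the ball of radius $\rho$ around $o$ in $\cC(S)$. A \emph{$\rho$-window} for an interval $[a,b]$ of indices is a table of at most $E^7$ records such that:
\begin{itemize}
\item its records lie within $K_0$ of a union of four geodesics;
\item every point of $[x_a,x_b]\cap B(\rho)$ is within $K_0$ of one of its records.
\end{itemize}

\begin{prop}\label{merge}
Let $\rho\leqslant12E\log L$, and let $[a,b]$ be divided into at most $k$ intervals. From $(\rho+12E)$-windows for these intervals, one can compute a $\rho$-window for $[a,b]$ in boundedly many steps.
\end{prop}

\begin{proof}
Let $V$ consist of the given windows and the initial records $x_a,x_b$. Compute an induced path for each connected pair. Call a connected pair $(u,v)$ \emph{admissible} if its path has at most $E^2$ vertices and $\varphi(u)\leqslant\varphi(t)\leqslant\varphi(v)$. If there is none, output the empty table. Otherwise choose admissible pairs $(u_1,v_1)$ with $\varphi(u_1)$ minimal and $(u_2,v_2)$ with $\varphi(v_2)$ maximal. Apply Proposition~\ref{straight} to each connected pair in $\{x_a,u_1\}\times\{x_b,v_2\}$ whose path has at most $E^3$ vertices, and output the union of the results.

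The size bound and the first property of a window are clear. For the second, we may assume that $J=[x_a,x_b]\cap B(\rho)$ is nonempty. Let $P$ be the polygonal path formed by the geodesics of the subintervals. Each point of $P\cap B(\rho+12E)$ has a record of $V$ within $K_0$.

We first show that the records attached in this way to $P\cap B(\rho+11E)$ lie in one component of $V$. Consider the distances from $o$ to the sides and corners of $P$. There are at most $2k+1$ of them, so some radius $\rho'$ between $\rho+11E$ and $\rho+12E-k^2$ differs from all of them by at least $k^2$. Consider an excursion of $P$ outside $B(\rho')$, from $p$ to $p'$. If it lies in one side, it stays in $B(\rho'+C)$, where we have records. Otherwise let $q,q'$ be its first and last corners. The part of $P$ between them avoids $B(\rho'+k^2-1)$ and has at most $k$ sides. So the Gromov product of $q$ and $q'$ at $o$ is at least $\rho'+k^2-Ck\geqslant\rho'$. The point $p$ lies between $q$ and a point of its side nearest to $o$, so it is close to $[o,q]$. Likewise $p'$ is close to $[o,q']$. Hence $d(p,p')$ is bounded by an absolute constant, and an edge of $V$ bypasses the excursion. This proves the assertion.

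Let $[j_-,j_+]$ be the range of $\pr$ on $J$. It contains $\pr(o)$. The geodesic $[x_a,x_b]$ lies within $Ck$ of $P$. If $j_-\leqslant10E$, put $u^*=x_a$. Otherwise let $u^*$ be a record attached to a point of $P$ within $Ck$ of the point of $[x_a,x_b]$ with parameter $j_--10E$. Define $v^*$ symmetrically. By the previous paragraph, $u^*$ and $v^*$ are connected. By Lemma~\ref{tube}(ii), their path has at most $E^2$ vertices. Records are within $\log^2L$ of their witnesses, so Lemma~\ref{clock} gives, for any two records,
\begin{equation}\label{mono}
\varphi(u)\leqslant\varphi(v)\quad\Longrightarrow\quad\pr(u)\leqslant\pr(v)+E .
\end{equation}
Together with $\varphi(a)\leqslant\varphi(t)\leqslant\varphi(b)$, this shows that $(u^*,v^*)$ is admissible.

If $j_-\leqslant10E$, put $u=x_a$. Otherwise put $u=u_1$. In the latter case \eqref{mono} gives $\pr(u_1)\leqslant j_--8E$ and $\pr(v_1)\geqslant j_--E$. So both $[u_1,v_1]$ and $[u^*,v^*]$ run along the part of $[x_a,x_b]$ with parameters in $[j_--7E,j_--2E]$. By Lemma~\ref{tube}(i), $u$ is in the component of $u^*$, at distance $O(E^2)$ from it. Define $v\in\{x_b,v_2\}$ symmetrically. Then $u$ and $v$ are connected, and by Lemma~\ref{tube}(ii) their path has at most $E^3$ vertices. So this path was straightened. As $J$ lies within an absolute distance of $[u,v]$, the second property follows.
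\end{proof}

\begin{proof}[Proof of Proposition~\ref{ball}]
Fix $t\leqslant s\leqslant\ell$. Divide $[0,s]$ repeatedly into at most $k$ nearly equal parts, until the intervals have length at most $1$. This takes $O(\log L/\log\log L)$ rounds. For an interval $[a,b]$ of length at most $1$, the record $x_a$ is a window of every radius. Proposition~\ref{merge} produces windows of radius $12E(i+1)$ for the intervals at depth $i$. The total depth in steps is $O(\log L/\log\log L)$, and so is the number of generations of records, as promised.

Over all $s$ and $t$, this computation involves polynomially many tests $zu=z'u'$, between elements of polynomial length. By Lemma~\ref{finger}, some fingerprint with polynomially bounded parameters answers all of them correctly. Replace the element in each record by its image under this fingerprint. Records now have $O(\log L)$ bits, and by Lemma~\ref{CM} all of them are computable in logspace. Following the addresses stored under (R1) back to an initial record, we can print a word for the element of any record.

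Let $\|z\|\leqslant N$, and write $z=z'h^{-1}$ as in Lemma~\ref{near}(ii). The element $z'$ is within $C$ of a point of some $[x_0,x_s]$. This point is within $C\log L$ of some $x_t$ with $t\leqslant s$. So $z'$ is at bounded distance from a record in the final window for $s$ and $t$. If $z_0$ is the element of this record, then $z'\in z_0\cL_r(z_0)$ for a constant $r$, by Lemma~\ref{moves}.

We therefore print all products $z_0uh^{-1}$, where $z_0$ comes from a final window, $u\in\cL_r(z_0)$ and $\size(h)\leqslant L^3$. We do this for all $s$, all $t$ and all fingerprints in the polynomial range. The bounds on memory and table sizes are enforced by truncation, so an unsuitable fingerprint only adds superfluous words. This proves Proposition~\ref{ball}, and with it Theorem~\ref{hull}.
\end{proof}

\section{Proofs of Theorems \ref{cand} and \ref{main}}\label{S:end}

\begin{lem}\label{irred}
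Given $x,y\in\Gamma$, one can print in logspace a list of elements of $G$ which contains an element conjugating $x$ to $y$, provided that $G$ contains one and that $x$ is periodic or pseudo-Anosov.
\end{lem}

\begin{proof}
We print a list for each type, so the type need not be determined.

Let $x$ be periodic. Its order is at most $n$. By Durham, Minsky and Sisto \cite{DMS}, sets of bounded cardinality in a mapping class group have coarsely equivariant barycentres, which lie in their hulls. Hence $H(\langle x\rangle)$ contains a pure element $z$ such that $z^{-1}xz$ has bounded length. Choose $z'$ likewise for $y$. Then $z'fz^{-1}$ is a conjugator for some $f$ in a fixed finite subset of $G$. These products can be listed by Theorem~\ref{hull}.

Let $x$ be pseudo-Anosov, and let $gxg^{-1}=y$ with $g\in G$. By (M1), there is a constant $M$ such that $x^M$ is pure and its translation length $\tau$ on $\cC(S)$ is large. Let $p$ and $p'$ be projections of $c_0$ to uniform quasi-axes of $x$ and $y$. A hierarchy path from $x^{-2M}$ to $x^{2M}$ has a point $z$ within $C$ of $p$. After multiplying $g$ on the left by a power of $y^M$, we have $d(gp,p')\leqslant\tau/2+C$. Projecting to the axis of $y$, we see that the two geodesics $[y^{\pm2M}g,y^{\pm2M}]$ stay at distance at least $\tau-C$ from $gz$. Since $gz\in H(y^{-2M}g,y^{2M}g)$, Lemma~\ref{transfer} gives $gz\in H(y^{-2M},y^{2M})$. So $g$ belongs to $H(y^{-2M},y^{2M})\,H(x^{-2M},x^{2M})^{-1}$, which can be listed.
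\end{proof}

\begin{proof}[Proof of Theorem~\ref{cand}]
Conjugate braids have equal exponent sums, so every lift of an element conjugating their images in $\Gamma$ conjugates the braids themselves. We may thus work in $\Gamma$. After conjugating $x$ by each of a fixed set of coset representatives, it suffices to find a pure conjugator when there is one. By Lemma~\ref{irred}, we may suppose that the canonical reduction system $\sigma$ of $x$ \cite{BLM} is nonempty. Whenever we choose below from a list or a finite set, the algorithm tries all choices.

Let $M$ be a constant such that $x^M$ is pure, and is trivial or pseudo-Anosov on each component of $S\setminus\sigma$. Each curve of $\sigma$ either bounds a pseudo-Anosov component $Z$, or is the core of an annulus $Z$ in which $x^M$ twists nontrivially. In both cases $d_Z(1,x^{jM})\geqslant j/C-C$. By (M4), $\sigma$ is carried by a pure element of $H(1,x^{jM})$, for a constant $j$. The same holds for $y$, and the two reduction systems are in the same $G$-orbit. Conjugating by elements of these hulls and of a finite set, we may assume that both systems equal the same standard multicurve $\sigma$. A pure conjugator $g$ now lies in $\Stab_G(\sigma)$. Also $x$ and $y$ permute the punctures, the curves of $\sigma$ and the complementary components in the same way.

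Choose a component $Z$ in each orbit, and let $m$ be the length of the orbit. The restrictions of $x^m$ and $y^m$ to $Z$ are periodic or pseudo-Anosov, and they are conjugate by the restriction of $g$. We obtain words for them from Lemma~\ref{split}, after splitting off one of finitely many coset representatives of $\Stab_G(\sigma)$ in $\Stab_\Gamma(\sigma)$. So Lemma~\ref{irred} provides a conjugator $h_Z\in G_Z$. (If $Z$ has three punctures, $h_Z=1$.) Using Lemma~\ref{split} again, write down $h\in\Stab_G(\sigma)$ which restricts to $y^ih_Zx^{-i}$ on $x^iZ$, for each chosen $Z$ and $0\leqslant i<m$. Then $hx$ and $yh$ agree on all components. Thus
$$h^{-1}yh=x\,T^v$$
for a multitwist $T^v$ with $v\in\Z^\sigma$. The entries of $v$ are polynomially bounded, since they are values of fixed homomorphisms $G\to\Z$ on a word of polynomial length.

We claim that the entries of $v$ sum to zero over each $x$-orbit $O\subset\sigma$. Let $\psi\colon\Stab_G(\sigma)\to\Z$ be the sum of the twist coordinates indexed by $O$, and put $\bar\psi(u)=\sum_{i=0}^{M-1}\psi(x^{-i}ux^i)$. As $x^M\in\Stab_G(\sigma)$, the homomorphism $\bar\psi$ is invariant under conjugation by $x$. With $u=h^{-1}g$ we have $T^v=x^{-1}uxu^{-1}$. Hence $M\sum_{\gamma\in O}v_\gamma=\bar\psi(T^v)=0$, as claimed.

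Taking partial sums along the orbits, we find a polynomially bounded $v'\in\Z^\sigma$ with $T^v=x^{-1}T^{v'}xT^{-v'}$. Then $hT^{v'}$ is a pure element conjugating $x$ to $y$. We have composed boundedly many logspace operations, so the list of all candidates $hT^{v'}$, with the preliminary conjugations restored, is printed in logspace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $n=2$ it suffices to compare exponent sums. For $n\geqslant3$, the algorithm of the introduction is correct by Theorem~\ref{cand}. It composes the logspace algorithm of that theorem with the logspace solution to the word problem, so it uses $O(\log\ell)$ bits of memory.
\end{proof}

\end{document}
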